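# KPZ fixed point fluctuations for $q$-TASEP

Claude

*Autonomous unpublished manuscript*

Imamura and Sasamoto showed that the position of one particle in the stationary $q$-TASEP has Baik–Rains fluctuations. They conjectured universal limits for the joint distributions and for the two-point function. We prove both conjectures as consequences of a more general theorem: for every $q\in(0,1)$, every density and general initial conditions, $q$-TASEP converges to the KPZ fixed point, jointly at several times. The main new ingredient is a variational formula for the particle positions, valid up to a polylogarithmic error.

## 1. Introduction

A growing interface in the one-dimensional Kardar–Parisi–Zhang (KPZ) class fluctuates on the scale $t^{1/3}$ and is correlated over distances $t^{2/3}$. On these scales it is expected to approach one Markov process, the KPZ fixed point. This process was constructed from TASEP by Matetski, Quastel and Remenik [MQR21]. It is a marginal of the directed landscape $\mathcal L$ of Dauvergne, Ortmann and Virág [DOV22]: by [NQR20], the fixed point started from $f$ is
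$$\mathfrak h(y,t)=\sup_{x\in\mathbb R}\,[f(x)+\mathcal L(x,0;y,t)].\tag{1.1}$$

Outside determinantal models, convergence is known for the KPZ equation [QS23, Vir20, Wu23], the O'Connell–Yor and log-gamma polymers [Vir20, Zha25], and ASEP and the stochastic six-vertex model [ACH24a, ACH24b]; see also [QS23]. It is remarked in [ACS26, §1.3] that the line ensemble method of [ACH24a] should extend to higher spin models. To our knowledge this has not been carried out.

The $q$-TASEP [BC14] is a basic higher spin model. Its particles occupy sites $\cdots<X_n<X_{n-1}<\cdots$ of $\mathbb Z$, and $X_n$ moves one step to the right at rate $1-q^{g_n}$, where $g_n=X_{n-1}-X_n-1$. We allow $X_n=\infty$, so that there may be a leading particle. For $\alpha\in(0,1)$, independent gaps with the law
$$q\mathrm{Po}(\alpha):\qquad \mathbb P(g=k)=(\alpha;q)_\infty\,\alpha^k/(q;q)_k$$
are stationary.

For fixed $q\in(0,1)$, the KPZ limit theorems known to us concern one particle at one time. For the step initial condition, Ferrari and Vető [FV15] and Barraquand [Bar15] obtained the GUE Tracy–Widom law. Barraquand also found the Baik–Ben Arous–Péché (BBP) laws when a few particles are slow. Imamura and Sasamoto [IS19] obtained the Baik–Rains law $F_0$ in the stationary case, and this was extended to the higher spin six-vertex model in [IMS20]. The order of the stationary variance was found in [BKS12]. Process limits were conjectured in [FV15] for the step case and in [IS19] for the stationary case.

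Fix $q,\alpha\in(0,1)$ and set
$$\rho=\sum_{j\ge0}\frac{\alpha q^j}{1-\alpha q^j},\quad \kappa=\sum_{j\ge0}\frac{q^j}{(1-\alpha q^j)^2},\quad \gamma^3=\sum_{j\ge0}\frac{\alpha^2q^{2j}}{(1-\alpha q^j)^3},\quad \chi=\alpha\kappa,\quad\eta=\chi-\rho .$$
Here $\rho$ and $\chi$ are the mean and variance of $q\mathrm{Po}(\alpha)$, and $\kappa,\eta,\gamma$ are the constants of [IS19]. For a large real parameter $N$ let
$$\sigma=\gamma N^{1/3},\qquad \mathbf p_N(x,t)=\big(\lfloor Nt-2\sigma^2x/\chi\rfloor,\ \kappa Nt\big),$$
$$\mathfrak h_N(x,t)=\frac{\alpha\tau-\rho n-(X_n(\tau)+n)}{\sigma}\quad\text{with }(n,\tau)=\mathbf p_N(x,t).\tag{1.2}$$
The limit theorem of [IS19] says that $\mathfrak h_N(0,1)$ converges in law to $F_0$ in the stationary case.

We say that $f_N\to f$ in the *hypograph sense* if, for every $x$, we have $\limsup f_N(x_N)\le f(x)$ for all sequences $x_N\to x$, and $f_N(x_N)\to f(x)$ for at least one such sequence. After functions are identified with their upper semicontinuous envelopes, this defines a compact metrizable topology on $[-\infty,\infty]$-valued functions [RW98, Ch. 7].

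**Theorem 1.1.** *For each $N$, start $q$-TASEP from an initial condition independent of the dynamics, and put $f_N=\mathfrak h_N(\cdot,0)$. Suppose that $f_N\to f$ in law in the hypograph sense, that $f\not\equiv-\infty$ almost surely, and that $\sup_x[f_N(x)-b|x|]$ is tight from above for some $b$. Then for any $t_1,\dots,t_d>0$,*
$$\big(\mathfrak h_N(\cdot,t_i)\big)_{i\le d}\longrightarrow\big(\mathfrak h(\cdot,t_i)\big)_{i\le d}$$
*in law for the topology of locally uniform convergence. Here $\mathfrak h$ is given by (1.1), with $\mathcal L$ independent of $f$.*

The step initial condition thus gives the parabolic Airy$_2$ process. The flat one, $X_n(0)=-n-\lfloor\rho n\rfloor$, gives the Airy$_1$ process and GOE Tracy–Widom fluctuations at every density.

In the stationary case we obtain more. Let $\mathsf C(n,\tau)=\operatorname{Cov}(g_n(\tau),g_0(0))$ be the two-point function of the gaps.

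**Theorem 1.2.** *Let the initial gaps be independent $q\mathrm{Po}(\alpha)$ variables, with $X_0(0)=0$. Let $\mathfrak h$ be (1.1) with $f$ a two-sided Brownian motion of variance $2$.*

1. *$\mathfrak h_N\to\mathfrak h$ in law, locally uniformly on $\mathbb R\times[0,\infty)$.*
2. *For large $N$ and all $r\ge0$, $\mathbb P(|\mathfrak h_N(0,1)|>r)\le Ce^{-cr}$. All joint moments of $\mathfrak h_N$ converge to those of $\mathfrak h$.*
3. *Put $\mathsf v(y)=\operatorname{Var}\mathfrak h(y,1)$. Then, weakly as probability measures,*
$$\frac1\chi\sum_{n\in\mathbb Z}\mathsf C(n,\kappa N)\,\delta_{\chi(N-n)/2\sigma^2}\longrightarrow\tfrac14\mathsf v''.$$

By [MQR21], $\mathfrak h(\cdot,1)$ is the stationary Airy process of [BFP10], and $\mathfrak h(0,1)$ has law $F_0$. The density $\mathsf v''/4$ is the scaling function of [PS04]. Theorem 1.2 therefore contains the limit theorem of [IS19] and the two conjectures stated after it.

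The last result concerns the coupling of different initial conditions. The field $\mathcal L_N$ of coupled step evolutions is defined in Section 2.

**Theorem 1.3.** *Under the basic coupling, $\mathcal L_N\to\mathcal L$ in finite-dimensional distributions. For finitely many deterministic initial conditions as in Theorem 1.1, the convergence there holds jointly, with the same $\mathcal L$.*

Theorem 1.3 uses the characterization of $\mathcal L$ in the preprint [DZ24]. Theorems 1.1 and 1.2 do not depend on it.

We identify the limit by the idea of Virág [Vir20] that BBP statistics determine the KPZ fixed point. His method was developed for polymers, whose evolution is linear in the initial condition. For $q=0$ there is an exact min-plus linearity [Sep99], but this fails for $q>0$. We show that it fails only by $O(\log^2N)$. The reason is that, given two suitably ordered copies of the process, the conditional mean of $q^{X_n+n}$ for a third copy solves a linear recursion with nonnegative coefficients. Beyond stationarity, the only exact solution of $q$-TASEP that we need is a one-point formula from [BCF14].

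Section 2 sets up the coupling, and Section 3 proves the variational formula. In Section 4 we use slow particles to identify the limit over one time interval. Theorems 1.1 and 1.3 are proved in Section 5, and Theorem 1.2 in Section 6. Appendix A contains a steepest descent analysis. Appendix B proves the version of Virág's characterization that we use.

**Remark.** Lemma 3.1 is related to the geometric tail bounds for labels of second class particles in [Rez95, BKS12]. Combining a one-sided bound with an equality in law is also central to [ACH24b]. The two-point function was treated for TASEP in [BFP14], and tail bounds for stationary ASEP were obtained in [LS23] by changes of measure like the one in Section 6.

## 2. $q$-TASEP and the basic coupling

### 2.1 Definitions

We work with the heights $h_n=X_n+n\in\mathbb Z\cup\{\infty\}$, which are nonincreasing in $n$. Then $g_n=h_{n-1}-h_n$, and we set $g_n=\infty$ whenever $h_{n-1}=\infty$. For $\mathbf p=(n,\tau)$ we write $h(\mathbf p)=h_n(\tau)$.

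Each label $n$ carries an independent rate one Poisson process on $\mathbb R$. Its points are called *rings*, and $\Pi_n$ is its counting measure. Each ring has an independent uniform mark $U\in(0,1)$. At a ring of $n$, the height $h_n$ increases by one if and only if $U>q^{g_n}$. In the *basic coupling* all initial conditions use the same rings and marks. A *slow particle* of rate $a<1$ has rings of rate $a$.

Starting from $(n,T)$, go back to the last ring of $n$, then to the preceding ring of $n-1$, and so on. The number $J$ of rings met before reaching time $0$ is Poisson with mean $T$. The value $h_n(T)$ depends on the initial condition only through the labels $n-J,\dots,n$. In particular the process is well defined.

We also run the labels $1,\dots,n$ during $[0,T]$ behind a prescribed nondecreasing step function $h_0$. The path $h_0$ and the values $h_1(0),\dots,h_n(0)$ are then called the *boundary data*.

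The coupling preserves two orders.

- **(O1)** If $h\le h'$ initially, or on the boundary, then $h\le h'$ always. Indeed, if $h_j=h'_j$, then $g_j\le g'_j$, so $h'_j$ jumps whenever $h_j$ does.
- **(O2)** A ring preserves the inequalities $g_j\le g'_j$ for all $j$. Indeed, if $h_j$ jumps then so does $h'_j$, and if only $h'_j$ jumps then $g_j<g'_j$ beforehand.

For $\mathbf p=(m,\tau)$, start the process at time $\tau$ from $h_j=0$ for $j\ge m$ and $h_j=\infty$ for $j<m$. Call the resulting height $D(\mathbf p;\mathbf p')$, with the value $\infty$ if $\mathbf p'$ is earlier than $\mathbf p$. By (O1),
$$h(\mathbf p')\le h(\mathbf p)+D(\mathbf p;\mathbf p'),\qquad D(\mathbf p;\mathbf p'')\le D(\mathbf p;\mathbf p')+D(\mathbf p';\mathbf p'').\tag{2.1}$$

### 2.2 Scaling

Put $\mu(n,\tau)=\alpha\tau-\rho n$ and $\xi(n,\tau)=\alpha\tau-\chi n$. Define
$$\mathcal L_N(\mathbf p;\mathbf p')=\frac{\mu(\mathbf p'-\mathbf p)-D(\mathbf p;\mathbf p')}{\sigma},\qquad \mathcal L_N(x,s;y,t)=\mathcal L_N\big(\mathbf p_N(x,s);\mathbf p_N(y,t)\big).$$
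By (2.1), $\mathcal L_N$ is superadditive. For a point $\mathbf p=(n,\tau)$ depending on $N$, we write $\mathbf p\to(x,t)$ if $\xi(\mathbf p)/2\sigma^2\to x$ and $n/N\to t$. For example, $\mathbf p_N(x,t)\to(x,t)$.

We use the following properties of $\mathcal L$ from [DOV22]. It is continuous, has independent increments in time, and satisfies
$$\mathcal L(x,r;z,t)=\max_y\,[\mathcal L(x,r;y,s)+\mathcal L(y,s;z,t)],\qquad r<s<t.$$
It is invariant under translations and $1{:}2{:}3$ scaling. The variable $\mathcal L(x,s;y,t)+(x-y)^2/(t-s)$ is $(t-s)^{1/3}$ times a GUE Tracy–Widom variable, and for fixed $s<t$ it grows at most polylogarithmically in $(x,y)$. In particular (1.1) is continuous in $y$ for the functions $f$ we consider.

We write
$$(f\cdot S)(u')=\sup_u\,[f(u)+S(u,u')],\qquad f\cdot S\cdot f'=\sup_{u,u'}\,[f(u)+S(u,u')+f'(u')].$$
The symbol $o_P(1)$ denotes a term tending to $0$ in probability. The positive constants $c,C$ do not depend on $N$.

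Finally, let
$$G(z)=\kappa(z-\alpha)-\eta\log\frac z\alpha+\log\frac{(z;q)_\infty}{(\alpha;q)_\infty}.$$
Summing the series for $\kappa$ and $\eta$ term by term gives
$$zG'(z)=\sum_{j\ge0}\frac{q^j}{(1-\alpha q^j)^2}\,\frac{(z-\alpha)^2}{z-q^{-j}}.\tag{2.2}$$
Hence $NG(\alpha e^{-w/\sigma})\to w^3/3$. Given $(n,\tau)$, we put $z=\alpha e^{-w/\sigma}$ and
$$\Theta(w)=\tau(z-\alpha)+n\log\frac{(z;q)_\infty}{(\alpha;q)_\infty}+\frac{\mu w}\sigma=nG(z)+\xi\Big(e^{-w/\sigma}-1+\frac w\sigma\Big).\tag{2.3}$$

The next lemma is the analogue of an identity for last passage percolation from [Rai00, EJS20].

**Lemma 2.1.** *Let $a=\alpha e^{-w/\sigma}$ and $a'=\alpha e^{-w'/\sigma}$ lie in $(0,1)$. Let $h_0$ be a Poisson process of rate $a$ started at $0$. Independently, let $g_1(0),\dots,g_n(0)$ be independent $q\mathrm{Po}(a')$ variables. Then*
$$\mathbb E\exp\Big((w'-w)\frac{\mu(n,\tau)-h_n(\tau)}\sigma\Big)=e^{\Theta(w')-\Theta(w)}.$$

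**Proof.** Let $\mathbb E'$ refer to the system in which $h_0$ has rate $a'$. Its gaps are stationary. On $[0,\tau]$ the original law has density $(a/a')^{h_0(\tau)}e^{(a'-a)\tau}$ with respect to it. Therefore
$$\mathbb E\,(a'/a)^{h_n(\tau)}=e^{(a'-a)\tau}\,\mathbb E'(a/a')^{g_1(\tau)+\dots+g_n(\tau)}=e^{(a'-a)\tau}\frac{(a';q)_\infty^n}{(a;q)_\infty^n}.$$
By (2.3) this is the claim. ∎

## 3. An approximate variational formula

**Lemma 3.1.** *Let $h^1,h,h^2$ be coupled evolutions of the labels $1,\dots,n$ during $[0,T]$, with deterministic boundary data satisfying $h=h^1\wedge h^2$. Suppose that $g^1_j\le g_j\le g^2_j$ for $1\le j\le n$ at all times. Then for $l>0$ and $\tau\le T$, conditionally on the ring times,*
$$\mathbb P\big(h_n(\tau)<h^1_n(\tau)\wedge h^2_n(\tau)-l\big)\le2q^l .$$

**Proof.** At a ring of $j$, let $p^1\ge p\ge p^2$ be the values of $q^{g^1_j},q^{g_j},q^{g^2_j}$ just before it. Say that the ring has type A if $U>p^1$, type B if $U\le p^2$, and type C if $p^2<U\le p^1$. Let $\mathcal F$ be generated by the times and types of all rings. It determines $h^1$ and $h^2$.

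The thresholds $p^1,p^2$ at a ring are determined by the ring times and the earlier types. So, given $\mathcal F$, the marks are independent, and each is uniform on the interval specified by its type.

Put $Z_j=q^{h_j}$, and define $Z^1_j,Z^2_j$ likewise. Just before a ring of $j$ we have $Z_{j-1}=pZ_j$. A ring of type A multiplies each of $Z_j,Z_j^1,Z_j^2$ by $q$, and a ring of type B changes nothing.

At a ring of type C, given $\mathcal F$ and the earlier marks, $h_j$ jumps with probability $(p^1-p)/(p^1-p^2)$. The conditional mean of the new value of $Z_j$ is therefore
$$Z_j-(1-q)\frac{p^1Z_j-Z_{j-1}}{p^1-p^2}=\frac{qp^1-p^2}{p^1-p^2}\,Z_j+\frac{1-q}{p^1-p^2}\,Z_{j-1}.\tag{3.1}$$
The two coefficients are $\mathcal F$-measurable. They are nonnegative, because $p^2<p^1$ forces $p^2\le qp^1$. Substituting $Z^1$ into the right side of (3.1) gives $Z^1_j$, and substituting $Z^2$ gives $qZ_j^2$. These are the actual new values of $Z^1_j$ and $Z^2_j$.

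Thus at every ring the field $Z^1+Z^2-\mathbb E[Z\mid\mathcal F]$ is updated linearly with nonnegative coefficients. It is nonnegative on the boundary, and hence everywhere:
$$\mathbb E\big[q^{h_n(\tau)}\mid\mathcal F\big]\le q^{h^1_n(\tau)}+q^{h^2_n(\tau)}.$$
Markov's inequality completes the proof. ∎

Suppose now that the boundary data of $h$ take the finite values $v_1<\dots<v_M$. For $i\le j$ define
$$\pi_{ij}(v)=\begin{cases}\max(v,v_i),&v\le v_j,\\ \infty,&v>v_j.\end{cases}$$
Let $h^{[i,j]}$ be the evolution whose boundary data are obtained by applying $\pi_{ij}$. Then $h^{[1,M]}=h$. The data of $h^{[i,i]}$ take only the values $v_i$ and $\infty$.

**Proposition 3.2.** *With probability at least $1-2MTq^l$, for all $\tau\le T$,*
$$h_n(\tau)\ge\min_{i\le M}h_n^{[i,i]}(\tau)-l\lceil\log_2M\rceil .$$

**Proof.** Let $i\le m<j$, and take $h^1=h^{[m+1,j]}$ and $h^2=h^{[i,m]}$. On the boundary, $h^{[i,j]}=h^1\wedge h^2$.

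For boundary values $v\le v'$, write $\Delta\pi=\pi(v')-\pi(v)$, with $\Delta\pi=\infty$ if $\pi(v')=\infty$. Then
$$\Delta\pi_{m+1,j}\le\Delta\pi_{ij}\le\Delta\pi_{im}.$$
For the first inequality, both sides are infinite if $v'>v_j$; otherwise, raising the lower cutoff can only reduce the increment. For the second, the right side is infinite if $v'>v_m$, and otherwise the two sides agree.

So the initial gaps of $h^1,h^{[i,j]},h^2$ are ordered, and the jumps of $h_0$ preserve this order. The rings preserve it by (O2). Lemma 3.1 therefore applies to this triple.

Split $[1,M]$ by repeated halving. There are $M-1$ splittings, in at most $\lceil\log_2M\rceil$ generations. The heights at label $n$ change only at the rings of $n$, whose expected number is $T$. A union bound over the splittings and these rings gives the result. ∎

For an evolution of all labels with $f_N=\mathfrak h_N(\cdot,0)$, and a point where $\mathfrak h_N(y,t)$ is finite, put
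$$\mathcal E_N=\mathfrak h_N(y,t)-\sup_x\,[f_N(x)+\mathcal L_N(x,0;y,t)].$$

**Corollary 3.3.** *Fix $t>0$. Uniformly over $y$ and the initial condition, $\mathcal E_N\ge0$ and*
$$\mathbb P(\mathcal E_N>r)\le CN^2\exp\big(-crN^{1/3}/\log N\big)+e^{-N},\qquad r>0.$$

**Proof.** Nonnegativity follows from (2.1). Let $(n,T)=\mathbf p_N(y,t)$ and $M=\lceil2T+N\rceil$. Replace the initial heights at labels $\le n-M$ by $\infty$. This changes $h_n(T)$ with probability at most $\mathbb P(J\ge M)\le e^{-N}$.

The new data take at most $M$ finite values. Each $h^{[i,i]}$ equals $h_m(0)+D((m,0);\cdot)$, where $m$ is the first remaining label with $h_m(0)=v_i$. Apply Proposition 3.2 with $l=\sigma r/\lceil\log_2M\rceil$. ∎

## 4. $q$-TASEP with slow particles

### 4.1 One-point limits

Let $\Gamma$ consist of the rays from $\infty e^{-3\pi i/4}$ to $0$ and from $0$ to $\infty e^{3\pi i/4}$, with the measure $du/2\pi i$. For $x,r\in\mathbb R$ and $\beta\in(-\infty,0)^k$, put
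$$E(w)=e^{w^3/3+xw^2-rw}\prod_{i=1}^k(w-\beta_i),\qquad K(u,u')=\frac1{2\pi i}\int_{c_0+i\mathbb R}\frac{E(w)}{E(u)}\frac{dw}{(w-u)(w-u')},$$
where $c_0>|x|$. Define $\Phi_{x,\beta}(r)=\det(1-K)_{L^2(\Gamma)}$. Shifting the variables by $x$ gives the usual contour form of the BBP distribution [BBP05, BCF14]:
$$\Phi_{x,\beta}(r)=F_{\rm BBP}(r+x^2;\beta_1+x,\dots,\beta_k+x).\tag{4.1}$$
For $k=0$, $F_{\rm BBP}$ is the GUE Tracy–Widom distribution.

**Proposition 4.1.** *Let $(n,\tau)\to(x,1)$. Consider $n$ particles of rate one and $k\ge0$ particles of rates $a_i=\alpha e^{-\beta_i/\sigma}$, in any order, with nothing ahead of them. Start them all at height $0$, and let $h$ be the height of the last one at time $\tau$. Then $(\mu(n,\tau)-h)/\sigma$ converges in law to $\Phi_{x,\beta}$.*

This result is due to Barraquand [Bar15], who proves the case of equal rates and states the general case in a remark. We need distinct rates, so a proof is included in Appendix A.

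Part (ii) of the next corollary is the slow decorrelation argument of [CFP12].

**Corollary 4.2.** *Let $\mathbf p\to(x,s)$ and $\mathbf p'\to(y,t)$, with $s<t$. Then*

(i) *$\mathcal L_N(\mathbf p;\mathbf p')\to\mathcal L(x,s;y,t)$ in law;*

(ii) *$\mathcal L_N(\mathbf p;\mathbf p')=\mathcal L_N(x,s;y,t)+o_P(1)$.*

**Proof.** Part (i) is Proposition 4.1 with $k=0$ and with $(t-s)N$ in place of $N$.

For (ii), put $\mathbf o=\mathbf p_N(x,s-\delta_N)$ and $\mathbf o'=\mathbf p_N(y,t+\delta_N)$. If $\delta_N\to0$ slowly enough, then (i) shows that $\mathcal L_N(\mathbf o;\mathbf p)$ and $\mathcal L_N(\mathbf p';\mathbf o')$ are $o_P(1)$. By superadditivity,
$$\mathcal L_N(\mathbf o;\mathbf o')\ge\mathcal L_N(\mathbf p;\mathbf p')+o_P(1).$$
The two sides have the same limit law by (i). Two ordered random variables with the same law are equal, so their difference is $o_P(1)$. The same holds for the pair $\mathbf p_N(x,s),\mathbf p_N(y,t)$, and one sequence $\delta_N$ can be chosen for both pairs. ∎

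**Lemma 4.3.** *Fix $y\in\mathbb R$, $t>0$ and $b>0$. For large $N$ and all $j\in\mathbb Z$,*
$$\mathbb E\exp\Big(\sup_{x\in[j,j+1]}\mathcal L_N(x,0;y,t)\Big)\le Ce^{-b|j|}.$$

**Proof.** We step back in time, as in [BSS14]. A maximizer $x^*$ can be chosen as a function of the rings after time $0$, and
$$\mathcal L_N(j,-1;y,t)\ge\mathcal L_N(j,-1;x^*,0)+\mathcal L_N(x^*,0;y,t).$$
By Corollary 4.2(i) and translation invariance, $\mathbb Ee^{\mathcal L_N(j,-1;x,0)}\ge c$ uniformly in $j$ and $x\in[j,j+1]$. By independence, it suffices to bound $\mathbb Ee^{\mathcal L_N(j,-1;y,t)}$.

Let $(n,\tau)=\mathbf p_N(y,t)-\mathbf p_N(j,-1)$. We may assume $n\ge0$. In Lemma 2.1, construct $h_0$ by thinning the rings of label $0$. Then $h_n(\tau)\le D((0,0);(n,\tau))$ by (O1), so
$$\mathbb Ee^{\mathcal L_N(j,-1;y,t)}\le e^{\Theta(w+1)-\Theta(w)}.$$
Since $n=N(t+1)-\xi/\chi$, formula (2.3) gives
$$\Theta(w)=(t+1)\big(w^3/3+o(1)\big)+\frac{\xi}{2\sigma^2}\big(w^2+o(1)\big),\qquad \frac\xi{2\sigma^2}=y-j+o(1),$$
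with errors uniform in $j$. Choose $2w+1=b+1$ for $j\ge0$, and $2w+1=-b-1$ for $j<0$. ∎

### 4.2 From slow particles to several points

For functions $B_1,\dots,B_k$ on $[0,\infty)$, the last passage curve is
$$\mathrm{LP}(B_1,\dots,B_k)(u)=\sup_{0=u_0\le\dots\le u_k=u}\ \sum_{i=1}^k\big[B_i(u_i)-B_i(u_{i-1})\big].$$
Let $F^\nu$ be this curve for independent Brownian motions of variance $2$ and drifts $\nu=(\nu_1,\dots,\nu_k)$. Let $\bar F^{\nu'}$ be an independent curve of the same kind, with $k'$ drifts.

Fix $x_-,x_+\in\mathbb R$ and set
$$n=\lfloor N\rfloor,\qquad\vartheta=2\sigma^2/\alpha,\qquad T_-=\vartheta x_-,\qquad T_+=\kappa N+\vartheta x_+.$$
On $Q=[0,\infty)^2$ define
$$S_N(u,u')=\mathcal L_N\big((1,T_-+\vartheta u);(n,T_+-\vartheta u')\big).$$
The two points converge to $(x_-+u,0)$ and $(x_+-u',1)$.

Let all entries of $\nu$ and $\nu'$ be negative. For $i\le k$, give the label $i-k$ the rate $\alpha e^{-\nu_i/2\sigma}$. For $i\le k'$, give the label $n+k'+1-i$ the rate $\alpha e^{-\nu'_i/2\sigma}$. Put
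$$B_{i,N}(u)=2\sigma u-\frac{\Pi_{i-k}(T_-,T_-+\vartheta u]}\sigma,\qquad \bar B_{i,N}(u)=2\sigma u-\frac{\Pi_{n+k'+1-i}(T_+-\vartheta u,T_+]}\sigma.$$
Let $F_N^\nu$ and $\bar F_N^{\nu'}$ be the last passage curves of these two families. They are independent of each other and of $S_N$. By Donsker's theorem they converge in law, locally uniformly, to $F^\nu$ and $\bar F^{\nu'}$.

The process $B_{i,N}(u)$ equals $(\nu_i+o(1))u$ plus a martingale of variance at most $3u$. Doob's inequality on dyadic intervals shows that, for each $\varepsilon>0$,
$$\sup_{u\ge0}\big[|B_{i,N}(u)-\nu_iu|-\varepsilon u\big]\quad\text{is tight as }N\to\infty.\tag{4.2}$$
The same holds for $\bar B_{i,N}$.

**Lemma 4.4.** *The variable $F_N^\nu\cdot S_N\cdot\bar F_N^{\nu'}$ converges in law to $\Phi_{x_+-x_-,\,(\nu,\nu')/2}$.*

**Proof.** Start the labels $1-k,\dots,n+k'$ at height $0$ at time $T_-$, with nothing ahead of them. All the estimates below hold simultaneously for all times in $[T_-,T_+]$, with probability tending to one.

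For a slow label $j$ other than the leading one,
$$0\le\min_{T_-\le\tau\le\tau'}\big[h_{j-1}(\tau)+\Pi_j(\tau,\tau']\big]-h_j(\tau')\le\log^2N.\tag{4.3}$$
The first inequality holds because $h_j\le h_{j-1}$. For the second, let $\tau$ be the last ring up to $\tau'$ at which $h_j$ did not jump, or $T_-$ if there is none. Then $h_j(\tau')=h_j(\tau)+\Pi_j(\tau,\tau']$. All $O(N)$ marks of label $j$ exceed $q^{\log^2N}$ with probability tending to one, and then $g_j(\tau)\le\log^2N$.

For the block of rate one particles,
$$0\le\min_{T_-\le\tau\le\tau'}\big[h_0(\tau)+D((1,\tau);(n,\tau'))\big]-h_n(\tau')\le C\log^2N.\tag{4.4}$$
The first inequality follows from (2.1) and $h_1\le h_0$. For the second, condition on $h_0$, which takes $O(N)$ values. Apply Proposition 3.2 with $l$ a large multiple of $\log N$.

To identify the minimum in that proposition, let $\tau_v$ be the time when $h_0$ leaves the value $v$. If $\tau_v\le\tau'$, the evolution attached to $v$ has height $h_0(\tau_v)-1+D((1,\tau_v);(n,\tau'))$ at $(n,\tau')$. Otherwise it has height $v\ge h_0(\tau')$. In both cases the height is at least the minimum in (4.4) minus one. This proves (4.4).

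The leading particle jumps at each of its rings. Composing (4.3) and (4.4) gives
$$\frac{\mu(n,T_+-T_-)-h_{n+k'}(T_+)}\sigma=F_N^\nu\cdot S_N\cdot\bar F_N^{\nu'}+o_P(1).$$
Now apply Proposition 4.1. ∎

**Proposition 4.5.** *Let $s<t$. For finitely many distinct $x_i$, distinct $y_j$, and real numbers $f_i,f'_j$,*
$$\max_{i,j}\big[f_i+\mathcal L_N(x_i,s;y_j,t)+f'_j\big]\longrightarrow\max_{i,j}\big[f_i+\mathcal L(x_i,s;y_j,t)+f'_j\big]\quad\text{in law}.$$

**Proof.** By translation, rescaling of $N$ and Corollary 4.2(ii), we may take $s=0$ and $t=1$. Choose $x_-<\min x_i$ and $x_+>\max y_j$, and put $u_i=x_i-x_-$ and $u'_j=x_+-y_j$. By Corollary 4.2(ii), we may replace $\mathcal L_N(x_i,0;y_j,1)$ by $S_N(u_i,u'_j)$.

*Step 1: subsequential limits.* Take $k=k'=1$ and $\nu=\nu'=-2$ in Lemma 4.4. Together with (4.2), this gives
$$S_N(u,u')\le C_N+3(u+u')\quad\text{on }Q,$$
with $C_N$ tight.

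Pass to a subsequence along which $C_N$, the hypograph of $S_N$ and the values $S_N(u_i,u_j')$ converge jointly in law. Call the last two limits $S$ and $M_{ij}$. Then $S$ is upper semicontinuous, $\sup[S-3(u+u')]<\infty$, and $S(u_i,u'_j)\ge M_{ij}>-\infty$.

Suppose that all drifts are less than $-5$. By (4.2), the function $F^\nu_N(u)+S_N(u,u')+\bar F_N^{\nu'}(u')$ is at most a tight constant minus $u+u'$. In a Skorokhod representation it converges in the hypograph sense, because the two curves converge locally uniformly to continuous limits. These two facts imply that its supremum converges. By Lemma 4.4,
$$F^\nu\cdot S\cdot\bar F^{\nu'}\ \text{ has law }\ \Phi_{x,(\nu,\nu')/2},\qquad x=x_+-x_-,\tag{4.5}$$
where the three factors are independent.

*Step 2: the Airy sheet.* We claim that (4.5) also holds for $\tilde S(u,u')=\mathcal L(x_-+u,0;x_+-u',1)$.

Consider last passage across $m$ standard Brownian motions, from time $2x'm^{-1/3}$ to time $1+2y'm^{-1/3}$. Subtract $2\sqrt m+2(y'-x')m^{1/6}$ and multiply by $m^{1/6}$. By [DOV22, Theorem 1.3], the result converges in law, locally uniformly, to $\mathcal L(x',0;y',1)$.

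Add $k$ lines before these and $k'$ lines after them, with drifts $\sqrt m+\beta_im^{1/6}$, where $\beta=(\nu,\nu')/2$. The rescaled passage value from $x_-$ to $x_+$ is then exactly the composition of $F^\nu$, the prelimiting sheet and $\bar F^{\nu'}$.

Put $T=1+2xm^{-1/3}$. By fact (B1) of Appendix B, the unscaled value has the law of $\sqrt T$ times the top eigenvalue of a GUE matrix with spikes $\sqrt m\,(1+(\beta_i+x+o(1))m^{-1/3})$. Moreover,
$$2\sqrt{mT}=2\sqrt m+2xm^{1/6}-(x^2+o(1))m^{-1/6}.$$
By (B3) and (4.1), the rescaled value converges in law to $\Phi_{x,\beta}$. This is the analogue of Lemma 4.4, so Step 1 applies to the Brownian model and proves the claim.

*Step 3: identification.* By Lemma B.1, the variable $\max[f_i+S(u_i,u'_j)+f'_j]$ has the same law as the corresponding variable for $\tilde S$. The same lemma, applied to one pair of points, shows that $S(u_i,u_j')$ has the law of $\mathcal L(x_i,0;y_j,1)$. So does $M_{ij}$, by Corollary 4.2(i). As $M_{ij}\le S(u_i,u_j')$, they are equal almost surely. Every subsequential limit therefore has the required law. ∎

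## 5. Long time limit

### 5.1 Several times

Let $\mathbb D\subset\mathbb R$ be countable and dense. By Corollary 4.2, the restrictions of $\mathcal L_N$ to arguments in $\mathbb D$ with $s<t$ are tight. Let $\mathcal M$ be a subsequential limit, and write $\mathcal M_{s,t}(x,y)=\mathcal M(x,s;y,t)$. In the next lemma all suprema are over $\mathbb D$.

**Lemma 5.1.** *For $s\in\mathbb D$ and $f:\mathbb D\to[-\infty,\infty]$, the processes $(f\cdot\mathcal M_{s,t})(y)$ and $(f\cdot\mathcal L_{s,t})(y)$, indexed by $y,t\in\mathbb D$ with $t>s$, have the same law.*

**Proof.** First fix $t$, and suppose that $f$ is real on a finite set and $-\infty$ elsewhere. Proposition 4.5 identifies the probabilities $\mathbb P((f\cdot\mathcal M_{s,t})(y_j)\le-f'_j\text{ for all }j)$, and so gives the claim. Increasing limits extend it to every $f$.

The field $\mathcal M$ is superadditive and has independent increments. For $r<s<t$ we therefore have
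$$\mathcal M(x,r;z,t)\ge\sup_y\,[\mathcal M(x,r;y,s)+\mathcal M(y,s;z,t)].$$
By the fixed-time case and independence, both sides have the law of $\mathcal L(x,r;z,t)$. Hence they are equal almost surely.

It follows that $f\cdot\mathcal M_{s,t'}=(f\cdot\mathcal M_{s,t})\cdot\mathcal M_{t,t'}$ for $s<t<t'$. The two processes are thus Markov in $t$, and by the fixed-time case they have the same transition laws. ∎

### 5.2 General initial conditions

**Proof of Theorem 1.1.** By passing to subsequences and using a Skorokhod representation, we may assume that $f_N\to f$ deterministically and that $f_N(x)\le C+b|x|$.

*Step 1: an upper bound in law.* We show that
$$\limsup_N\mathbb P(\mathfrak h_N(y,t)\ge r)\le\mathbb P(\mathfrak h(y,t)\ge r).\tag{5.1}$$
By Corollary 3.3,
$$\mathfrak h_N(y,t)=\sup_x\,[f_N(x)+\mathcal L_N(x,0;y,t)]+o_P(1).$$
Apply Lemma 4.3 with $b+1$ in place of $b$. It shows that the part of this supremum over $|x|\ge L$ exceeds $r-1$ with probability at most $Ce^{-r-L}$. It remains to bound the part $Y$ over $|x|\le L$.

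Divide $[-L,L]$ into closed intervals $I_i$ of length $\delta$, with left endpoints $x_i$. Choose a maximizer $x^*\in I_{i^*}$ for $Y$ as a function of the rings after time $0$. Superadditivity gives
$$Y\le\max_i\Big[\sup_{I_i}f_N+\mathcal L_N(x_i,-\delta;y,t)\Big]-\mathcal L_N(x_{i^*},-\delta;x^*,0).$$
By independence and Corollary 4.2(i), for every $\varepsilon>0$,
$$\lim_{\delta\to0}\limsup_N\mathbb P\big(\mathcal L_N(x_{i^*},-\delta;x^*,0)<-\varepsilon\big)=0.$$

Also $\limsup_N\sup_{I_i}f_N\le\sup_{I_i}f$. By Proposition 4.5, the maximum over $i$ is asymptotically dominated in law by $\max_i[\sup_{I_i}f+\mathcal L(x_i,-\delta;y,t)]$. Since $\mathcal L$ is continuous, this tends as $\delta\to0$ to
$$\sup_{|x|\le L}[f(x)+\mathcal L(x,0;y,t)]\le\mathfrak h(y,t).$$
Letting $\delta\to0$, then $\varepsilon\to0$, then $L\to\infty$ proves (5.1).

*Step 2: finite-dimensional distributions.* Choose $\mathbb D$ to contain $0$, the times and positions under consideration, and a maximizer of $f$ on each compact interval with rational endpoints. The supremum in (1.1) may then be restricted to $\mathbb D$.

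Pass to a subsequence along which $\mathcal L_N$ and $\mathfrak h_N$, restricted to $\mathbb D$, converge jointly to $\mathcal M$ and to a $[-\infty,\infty]$-valued field $\mathfrak m$. For $x\in\mathbb D$ with $f(x)>-\infty$, take $x_N\to x$ with $f_N(x_N)\to f(x)$. By (2.1) and Corollary 4.2(ii),
$$\mathfrak h_N(y,t)\ge f(x)+\mathcal L_N(x,0;y,t)+o_P(1).$$
Hence $\mathfrak m(y,t)\ge(f\cdot\mathcal M_{0,t})(y)$. The right side has the law of $\mathfrak h(y,t)$ by Lemma 5.1, and the left side is stochastically dominated by that law by (5.1). Therefore
$$\mathfrak m(y,t)=(f\cdot\mathcal M_{0,t})(y)\quad\text{almost surely}.\tag{5.2}$$
By Lemma 5.1, the finite-dimensional distributions converge.

*Step 3: equicontinuity.* Fix $t>0$. Call a sequence of evolutions *regular* if the modulus of continuity $\omega_N$ of $\mathfrak h_N(\cdot,t)$ on each compact interval satisfies
$$\lim_{\delta\to0}\limsup_N\mathbb P(\omega_N(\delta)>\varepsilon)=0\quad\text{for all }\varepsilon>0.$$
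The stationary evolution is regular by Donsker's theorem.

Suppose that two sequences satisfy the hypotheses of the theorem and have ordered gaps. If one is regular, so is the other. Indeed, by (O2) their difference is monotone in $y$, so its oscillation on an interval is its increment between the endpoints. By Step 2 and the continuity of both limits, these increments are uniformly small over a fine grid.

Choose $x_0$ with $f\not\equiv-\infty$ on $(-\infty,x_0)$, and let $m$ be the label of $\mathbf p_N(x_0,0)$. To *truncate* an initial condition, set its heights at labels $<m$ equal to $\infty$. Consider the following five initial conditions:

1. the stationary one;
2. its truncation;
3. the step at $m$, of height $\lfloor-\rho m\rfloor$;
4. the truncation of the given one;
5. the given one.

Consecutive members have ordered gaps. Along a subsequence all five satisfy the hypotheses of the theorem. For the first two this follows from Donsker's theorem and Doob's inequality, and for the fourth from compactness of the hypograph topology. So the given evolution is regular. Together with Step 2, this proves the theorem. ∎

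**Proof of Theorem 1.3.** We use [DZ24, Theorem 1.1] and the remark following it, which allows any countable dense index set. They state that a superadditive field on $\mathbb D$ with independent time increments is a directed landscape, provided that $\mathcal M(x,s;\cdot,\cdot)$ has the law of $\mathcal L(x,s;\cdot,\cdot)$ for each $(x,s)$.

Lemma 5.1 verifies this condition for every subsequential limit $\mathcal M$. For the second assertion, choose $\mathbb D$ to suit all the initial conditions. Then (5.2) holds for each of them with the same $\mathcal M$. ∎

## 6. Stationary case

We now prove Theorem 1.2, starting with the tail bound.

### 6.1 Tails

Write $\mathfrak h_N=\mathfrak h_N(0,1)$ and $n=\lfloor N\rfloor$. We have
$$|h_n(\kappa N)|\le g_1(0)+\dots+g_n(0)+\Pi_n(0,\kappa N].$$
For $r>N$, the bound therefore follows from the exponential Chebyshev inequality.

Let $1\le r\le N$. By Corollary 3.3, $\mathbb P(\mathcal E_N>r/2)\le Ce^{-r}$ for any initial condition. Let $Y^L$ and $\bar Y^L$ be the suprema of $f_N(x)+\mathcal L_N(x,0;0,1)$ over $|x|\le L$ and $|x|\ge L$ respectively.

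Let $\mathbb P'$ be the law obtained by giving the initial gaps $g_j$, $j\ge1$, the parameter $\alpha e^{1/\sigma}$. Under both $\mathbb P$ and $\mathbb P'$, Doob's inequality gives $\mathbb E\exp(\sup_{[j,j+1]}f_N)\le Ce^{C|j|}$. By Lemma 4.3 and independence, for every $b$ and under both laws,
$$\mathbb Ee^{\bar Y^L}\le C_be^{-bL}.\tag{6.1}$$
Taking $L=0$ gives $\mathbb P(\mathfrak h_N>r)\le Ce^{-r/2}$.

For the lower tail we use Burke's theorem in the form [IS19, Proposition 2.1]. It shows that under $\mathbb P'$ the path $h_0$ is a Poisson process of rate $\alpha$. This path is independent of the initial gaps and rings with $j\ge1$. Lemma 2.1, with $w=0$ and $w'=-1$, gives $\mathbb E'e^{-\mathfrak h_N}\le C$.

Take $L=r/12$ and $b=18$ in (6.1). Then
$$\mathbb P'(Y^L\le-r)\le\mathbb P'(\mathfrak h_N\le-r/2)+\mathbb P'(\bar Y^L>-r)+\mathbb P'(\mathcal E_N>r/2)\le Ce^{-r/2}.$$
The variable $Y^L$ involves at most $2\sigma^2L/\chi$ of the modified gaps. For each of them, the likelihood ratio $d\mathbb P/d\mathbb P'$ has second moment
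$$\frac{(\alpha;q)_\infty^2}{(\alpha e^{1/\sigma};q)_\infty(\alpha e^{-1/\sigma};q)_\infty}=\exp\frac{\chi+o(1)}{\sigma^2}$$
under $\mathbb P'$. Since $\mathfrak h_N\ge Y^L$, the Cauchy–Schwarz inequality gives
$$\mathbb P(\mathfrak h_N\le-r)\le e^{3L/2}\,\mathbb P'(Y^L\le-r)^{1/2}\le Ce^{-r/8}.$$

### 6.2 Space-time limit and moments

Apply the tail bound with $N=\tau/\kappa$, and then move to the label $n$ across $O(1+|\xi(n,\tau)|)$ independent gaps at time $\tau$. For bounded $\tau$, use the number of rings instead of the tail bound. This gives, for every $p<\infty$,
$$\|h_n(\tau)-\mu(n,\tau)\|_p\le C_p\big(1+\tau^{1/3}+|\xi(n,\tau)|^{1/2}\big).$$
The increments of $h$ are stationary in both label and time, so
$$\|\mathfrak h_N(y,t)-\mathfrak h_N(y',t')\|_p\le C_p\big(N^{-1/3}+|t-t'|^{1/3}+|y-y'|^{1/2}\big).\tag{6.2}$$

By Kolmogorov's criterion, the interpolations of $\mathfrak h_N$ from the grid $N^{-1}\mathbb Z^2$ are tight on compact sets. One grid cell involves boundedly many labels and a bounded time interval. The oscillation of $\sigma\mathfrak h_N$ on a cell is therefore controlled by boundedly many gaps and Poisson variables, and it has a uniform exponential tail. So the largest oscillation of $\mathfrak h_N$ over $O(N^2)$ cells is $o_P(1)$.

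To identify the limit, realize $f_N\to f$ almost surely and locally uniformly, and apply Theorem 1.1 conditionally on the initial condition. This proves part 1. Together with (6.2) and $\mathfrak h_N(0,0)=0$, it gives the convergence of moments in part 2.

### 6.3 Two-point function

Let $V(n)=\operatorname{Var}h_n(\kappa N)$. As in [PS04, BFP14], expanding the covariance of two increments and using translation invariance gives
$$2\,\mathsf C(n,\kappa N)=V(n+1)-2V(n)+V(n-1).\tag{6.3}$$

By (O2), $\mathbb E[g_n(\tau)\mid g_0(0)]$ is nondecreasing in $g_0(0)$. So $\mathsf C\ge0$ and $V$ is convex. For fixed $N$ we have $\sqrt{V(n)}=\sqrt{\chi|n|}+O(1)$, so the slopes of $V$ tend to $\pm\chi$. Hence $\sum_n\mathsf C(n,\kappa N)=\chi$.

By part 2 and (6.2), $\operatorname{Var}\mathfrak h_N(y,1)\to\mathsf v(y)$, locally boundedly. Let $\phi$ be smooth and compactly supported. Summation by parts in (6.3), with mesh $\chi/2\sigma^2$, gives
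$$\frac1\chi\sum_n\mathsf C(n,\kappa N)\,\phi\Big(\frac{\chi(N-n)}{2\sigma^2}\Big)\longrightarrow\frac14\int\mathsf v(y)\phi''(y)\,dy.$$

The function $\mathsf v$ is convex. Since $\mathfrak h(y,1)-\mathfrak h(0,1)$ has variance $2|y|$, we have $\mathsf v(y)\sim2|y|$ as $|y|\to\infty$. So $\mathsf v''/4$ has mass one, and the convergence is weak. This completes the proof of Theorem 1.2. ∎

## Appendix A. Proof of Proposition 4.1

We follow the approach of [FV15, Bar15]. Put
$$\Psi(z)=e^{\tau z}(z;q)_\infty^n\prod_{i=1}^k(z/a_i;q)_\infty.$$
Let $\mathcal C=\{\alpha(1+ye^{\pm i\pi/4}):y\ge0\}$, oriented downwards, with the measure $dv/2\pi i$. All rates exceed $\alpha$. For $\zeta<0$,
$$\mathbb E\frac1{(\zeta q^h;q)_\infty}=\det(1+K_N)_{L^2(\mathcal C)},\tag{A.1}$$
$$K_N(v,v')=\sum_{1\le j<s_0}\frac{\zeta^j\,\Psi(q^jv)}{\Psi(v)(q^jv-v')}-\frac1{2\pi i}\int_{s_0+i\mathbb R}\frac{\pi(-\zeta)^s}{\sin\pi s}\,\frac{\Psi(q^sv)}{\Psi(v)}\,\frac{ds}{q^sv-v'},$$
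where $s_0$ is any non-integer with $q^{s_0}|v|<\alpha$.

This is [BCF14, Theorem 4.13], see also [Bar15, Theorem 2], with the $s$-contour moved to a vertical line. The formula is quoted in [Bar15] for rays of angle $\varphi<\pi/4$. For fixed $n,\tau$, the kernel is continuous and $O(e^{-c|v|})$ uniformly in $\varphi\in[\pi/8,\pi/4]$, so the formula extends to $\varphi=\pi/4$.

**Lemma A.1.** *There are $c,\varepsilon>0$ such that, for $v=\alpha(1+ye^{\pm i\pi/4})$,*

(a) *$\operatorname{Re}G(v)\ge c\min(y^3,y)$;*

(b) *$\operatorname{Re}[G(v)-G(q^jv)]\ge c|v|$ whenever $j\ge1$ and $|q^jv|\ge\alpha-\varepsilon$.*

**Proof.** By symmetry we work in the upper half-plane. Put $\psi=\arg(z-\alpha)$ and $\psi_j=\arg(z-q^{-j})$, so that $0<\arg z<\psi<\psi_j<\pi$. There are three monotonicity statements.

- If $\psi\in[\pi/4,\pi/2]$, each term of (2.2) has argument $2\psi-\psi_j\in(-\pi/2,\pi/2)$. So in this sector $\operatorname{Re}G$ increases strictly along rays from the origin.
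- If $\psi=\pi/4$, each term of $e^{i\pi/4}G'(z)$ has argument $3\pi/4-\psi_j-\arg z\in(-\pi/2,\pi/2)$. So $\operatorname{Re}G$ increases strictly along $\mathcal C$ away from $\alpha$.
- For $z=|z|e^{i\phi}$,
$$\partial_\phi\operatorname{Re}G(z)=-\operatorname{Im}z\,\Big(\kappa-\sum_jq^j|1-zq^j|^{-2}\Big),\tag{A.2}$$
which is nonpositive when $\operatorname{Re}z\le\alpha$.

As $y\to0$, $\operatorname{Re}G(v)\sim\gamma^3y^3/(3\sqrt2)$. As $y\to\infty$, $\operatorname{Re}G(v)=\kappa\operatorname{Re}v+O(\log^2|v|)$. With the second statement, this gives (a).

For large $|v|$ and $|q^jv|\ge\alpha/2$ we have $\operatorname{Re}G(q^jv)\le q\kappa\operatorname{Re}v+C\log^2|v|$, which gives (b). For bounded $v$, by compactness it suffices to show that $\operatorname{Re}G(z)<\operatorname{Re}G(v)$ when $z=q^jv$ and $|z|\ge\alpha$.

If $\operatorname{Re}z\ge\alpha$, use the first statement. Otherwise rotate $z$ clockwise until its real part is $\alpha$, then move radially to $\mathcal C$, and then follow $\mathcal C$ outwards to $v$. Along this route $\operatorname{Re}G$ never decreases, and on the last part it increases strictly. ∎

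Take $\zeta=-q^{\sigma r-\mu}$, with $\mu=\mu(n,\tau)$. As a function of $(\mu-h)/\sigma$, the integrand on the left of (A.1) lies in $[0,1]$ and converges to $\mathbf 1_{(-\infty,r)}$ uniformly away from $r$. Since $\Phi_{x,\beta}$ is a continuous distribution function, it suffices to prove that $\det(1+K_N)\to\Phi_{x,\beta}(r)$.

Write $v=\alpha e^{-u/\sigma}$ and $z=q^sv=\alpha e^{-w/\sigma}$. Then $w=u+\theta s$, where $\theta=\sigma\log(1/q)$, and
$$\frac{(-\zeta)^s\Psi(z)}{\Psi(v)}=\frac{E_N(w)}{E_N(u)},\qquad E_N(w)=e^{\Theta(w)-rw}\prod_{i=1}^k\frac{\sigma\,(z/a_i;q)_\infty}{(q;q)_\infty}.$$
By (2.3), $E_N\to E$ locally uniformly. We parametrize each ray of $\mathcal C$ by $Y=\sigma y$, and bound three pieces.

*The denominator.* Put $m=\min(Y,\sigma)$. By Lemma A.1(a) and (2.3),
$$\operatorname{Re}[\Theta(u)-ru]\ge Y(cm^2-Cm-C).$$
The product over $i$ is bounded away from zero on $\mathcal C$, because $a_i-\alpha\ge c/\sigma$. So $|E_N(u)|\ge ce^Y$ for large $N$.

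*The integral.* Take $\operatorname{Re}w=c_0\in\{|x|+1,|x|+2\}$, chosen so that $s_0$ is at distance at least $1/(2\theta)$ from $\mathbb Z$. Then $\theta|\sin\pi s|\ge1$ and $\sigma|z-v'|\ge c$.

The computation in (A.2) gives $\partial_\phi\operatorname{Re}\Theta=-\operatorname{Im}z\,(\tau-n\sum_jq^j|1-zq^j|^{-2})$. The bracket is at least
$$\tau-n\sum_j\frac{q^j}{(1-|z|q^j)^2}=\frac{2\sigma^2}\alpha\big(x+c_0+o(1)\big).$$
The product in $E_N(w)$ is $O((1+|\operatorname{Im}w|)^k)$. Hence $|E_N(w)|\le Ce^{-c(\operatorname{Im}w)^2}$ for $|\operatorname{Im}w|\le\pi\sigma$.

The modulus $|E_N(w)|$ has period $2\pi\sigma$ in $\operatorname{Im}w$. On the $l$-th period, $l\neq0$, we have $\theta|\sin\pi s|\ge c\sigma e^{c|l|}$. So the integral term, multiplied by $|dv/dY|$, is at most $Ce^{-Y}$, and the periods $l\ne0$ contribute $O(\sigma^{-1}e^{-Y})$.

*The residues.* There are $O(\log(2+|v|))$ of them, and $|q^jv-v'|\ge c$. By Lemma A.1(b), each is at most $\exp(-cN|v|+C\sigma^2|v|)$. Their sum is $o(1)e^{-Y}$.

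Now fix $Y,Y'$ and $w$. We have $\theta\sin\pi s\to\pi(w-u)$, $z-v'\sim-\alpha(w-u')/\sigma$ and $dv\sim-\alpha\,du/\sigma$. By dominated convergence, $K_N(v,v')\,dv\to-K(u,u')\,du$, with $\mathcal C$ turning into $\Gamma$. The bound $Ce^{-Y}$ and Hadamard's inequality justify passing to the limit in the Fredholm series. ∎

## Appendix B. BBP statistics determine the limit

We use four facts about random matrices. Let $H$ be a $k\times k$ Hermitian Brownian motion, with diagonal entries of variance $2u$ at time $u$. Let $H_m$ be an $m\times m$ GUE matrix with entries of variance one.

**(B1)** As processes, $F^\nu(u)$ and $\lambda_{\max}(H(u)+u\operatorname{diag}\nu)$ have the same law [AOW19]; see also [FW20, §3.1].

**(B2)** Let $\nu_1<\dots<\nu_k$. Take a uniform real Gelfand–Tsetlin pattern with top row $\nu$, and let $e_i$ be the largest entry in its row of length $i$. Let $B_1,\dots,B_k$ be independent driftless Brownian motions of variance $2$, independent of the pattern, and put $L_i=\mathrm{LP}(B_i,\dots,B_k)$. Then $\max_i[e_i+L_i(u)]$ and $\lambda_{\max}(\operatorname{diag}\nu+H(u))$ have the same law as processes [War07, AOW19].

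**(B3)** Let $P_m$ be Hermitian of fixed rank, with nonzero eigenvalues $\sqrt m\,(1+(b_i+o(1))m^{-1/3})$. Then $m^{1/6}(\lambda_{\max}(H_m+P_m)-2\sqrt m)$ converges in law to $F_{\rm BBP}(\cdot\,;b)$ [BBP05, Péc06, BV16].

**(B4)** For $0<\varepsilon\le1$, $\mathbb P(\lambda_{\max}(H_m)\ge2\sqrt m(1+\varepsilon))\le Ce^{-cm\varepsilon^{3/2}}$ [LR10].

The next lemma is a variant of the characterization theorem of [Vir20]. The outline of the proof is also taken from there: invert time, invert the Gelfand–Tsetlin kernel as in [DW08], and approximate narrow wedges.

**Lemma B.1.** *Let $S,\tilde S:Q\to[-\infty,\infty)$ be random upper semicontinuous functions. Suppose that, almost surely, neither is identically $-\infty$ and both are bounded above by a random constant plus $3(u+u')$. Suppose that, with independent factors,*
$$F^\nu\cdot S\cdot\bar F^{\nu'}\overset d=F^\nu\cdot\tilde S\cdot\bar F^{\nu'}$$
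*for all $k,k'\ge1$ and all drifts less than $-5$. Then for finitely many distinct $u_i>0$, distinct $u'_j>0$, and real $f_i,f'_j$,*
$$\max_{i,j}\,[f_i+S(u_i,u_j')+f_j']\overset d=\max_{i,j}\,[f_i+\tilde S(u_i,u_j')+f_j'].$$

**Proof.** *Step 1: time inversion.* For $m\le k$, put $\lambda_m(u)=uL_{k+1-m}(1/u)$ and $\lambda_m(0)=0$. These curves increase with $m$. The process $uH(1/u)$ has the law of $H(u)$. So, by (B1), $\lambda_m$ has the law of the top eigenvalue of an $m\times m$ Hermitian Brownian motion.

For $e\in\mathbb R^k$ define
$$F_e(u)=\max_{i\le k}\,[e_iu+\lambda_{k+1-i}(u)].$$
By (B1), (B2) and time inversion, $F^\nu$ has the law of $F_e$ with $e$ random as in (B2). Let $\bar F_{e'}$ be an independent family of the same kind.

*Step 2: deterministic slopes.* For a bounded continuous function $\phi$, put
$$\psi(e,e')=\mathbb E\phi(F_e\cdot S\cdot\bar F_{e'})-\mathbb E\phi(F_e\cdot\tilde S\cdot\bar F_{e'}).$$
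Since $\lambda_m(u)=o(u)$, both suprema are finite when all slopes are less than $-5$. They are convex in $(e,e')$, and hence continuous. So $\psi$ is continuous. By hypothesis, its integral over pairs of patterns with top rows $\nu,\nu'$ vanishes.

For a continuous function $\psi_0(e)$, let $I_k[\psi_0](\nu)$ be its integral over patterns with top row $\nu$. Then $I_1[\psi_0]=\psi_0$ and
$$I_k[\psi_0](\nu)=\int_{\nu_1}^{\nu_2}dz_1\cdots\int_{\nu_{k-1}}^{\nu_k}dz_{k-1}\ I_{k-1}[\psi_0(\cdot,\nu_k)](z).$$
Differentiating successively in $\nu_1,\dots,\nu_{k-1}$ gives $\pm I_{k-1}[\psi_0(\cdot,\nu_k)](\nu_1,\dots,\nu_{k-1})$. By induction, if $I_k[\psi_0]$ vanishes on all increasing vectors with entries below some level, then so does $\psi_0$.

Apply this in $e$ and then in $e'$. We obtain
$$F_e\cdot S\cdot\bar F_{e'}\overset d=F_e\cdot\tilde S\cdot\bar F_{e'}\tag{B.1}$$
for all increasing $e,e'$ with entries below $-5$. By continuity it also holds for nondecreasing $e,e'$.

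*Step 3: the shape of $\lambda_m$.* As $m\to\infty$,
$$\lambda_m(u)\le2\sqrt{2mu}+o_P(1)(1+u)\quad\text{uniformly in }u\ge0.\tag{B.2}$$
By time inversion it suffices to consider $u\le1$. Apply (B4) with $\varepsilon=m^{-7/12}$ at each multiple of $m^{-4}$, and take a union bound. Between consecutive multiples, with probability tending to one, no matrix entry moves by more than $m^{-3/2}$. The top eigenvalue then moves by at most $m^{-1/2}$. This proves (B.2).

For fixed $u$ we also have $\lambda_m(u)=2\sqrt{2mu}+o_P(1)$, by (B3) with $P_m=0$.

*Step 4: narrow wedges.* Order the points as $u_1<\dots<u_d$. For large $R$ put
$$m_i=\Big\lceil\frac{(R+f_i)^2}{2u_i}\Big\rceil,\qquad \omega_i=\sqrt{2m_i/u_i}.$$
Both sequences decrease in $i$ and tend to infinity with $R$. Moreover $\omega_iu_i=R+f_i+o(1)$, and
$$2\sqrt{2m_iu}-\omega_iu=\omega_iu_i-\omega_i(\sqrt u-\sqrt{u_i})^2.$$

Take $k=m_1$, and set $e_{k+1-m}=-\omega_i$ for $m_{i+1}<m\le m_i$, where $m_{d+1}=0$. The vector $e$ is nondecreasing. Since $\lambda_m$ increases with $m$, we have $F_e(u)=\max_i[\lambda_{m_i}(u)-\omega_iu]$. By Step 3, as $R\to\infty$,
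$$F_e(u_i)-R\ge f_i+o_P(1),$$
$$F_e(u)-R\le\max_i\big[f_i-\omega_i(\sqrt u-\sqrt{u_i})^2\big]+o_P(1)(1+u).$$

Choose $e'$ in the same way from $u'_j$ and $f'_j$. Then
$$F_e\cdot S\cdot\bar F_{e'}-2R\longrightarrow\max_{i,j}\,[f_i+S(u_i,u'_j)+f'_j]\quad\text{in probability}.$$
The lower bound comes from evaluating at $(u_i,u'_j)$. For the upper bound, the linear growth bound on $S$ shows that the supremum outside any neighbourhood of these points tends to $-\infty$. Upper semicontinuity controls the supremum near them.

The same convergence holds for $\tilde S$, so (B.1) gives the lemma. ∎
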